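\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CP}{{\mathbb C}\mathrm{P}^1}
\newcommand{\R}{{\mathbb R}}
\newcommand{\SL}{\operatorname{SL}(2,\R)}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cB}{{\mathcal B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{NNTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Right-angled billiards and the Kronecker limit formula]
{Right-angled billiards and the Kronecker limit formula for quadratic
differentials on $\CP$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Kronecker limit formula for every meromorphic quadratic
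differential with at most simple poles on $\CP$. The zeta function of its
cylinders has an explicit constant term, up to a number depending only on the
orbit closure. The formula comes from a version of Ohm's law: the moduli of
the cylinders separating two points add up to the electrical resistance
between these points.

For billiards we obtain counting constants which are valid for every
right-angled table, with a bounded remainder. We also recover the Riemann map
of the table from its closed trajectories.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Athreya, Eskin and Zorich~\cite{AEZ} showed that the number of trajectories
joining two corners of almost any right-angled billiard depends, to leading
order, only on the area and on the two angles. Exceptional tables have other
constants. We ask how much of this universality holds for \emph{every} table,
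and in which term of the count the shape of the table first appears. For
closed trajectories weighted by area we find a universal law for each pair of
corners, and we identify the second term.

\subsection{The Kronecker limit formula for flat spheres}

By a \emph{flat sphere} we mean a pair $S=(\CP,q)$, where
\begin{equation}\label{eq:q}
q=K\prod_{i=1}^n(z-z_i)^{k_i-2}\,dz^2,\qquad k_i\in\{1,2,3,\dots\},\qquad
\sum_{i=1}^n(2-k_i)=4 .
\end{equation}
The metric $|q|$ has cone angle $\pi k_i$ at the point $P_i$ with coordinate
$z_i$. The points are named, and marked regular points ($k_i=2$) are allowed.
We write $\cQ_1$ for the stratum of such surfaces of area one.

Closed geodesics avoiding the $P_i$ fill maximal open cylinders. A cylinder
$C$ has circumference $\ell(C)$, height $h(C)$ and modulus
$\Mod(C)=h(C)/\ell(C)$. Put
\begin{align}
b&=\frac1{4\pi}\sum_{i=1}^n\Big(\frac4{k_i}-k_i\Big),\label{eq:b}\\
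R(S)&=\frac b2\log|K|-\frac1{4\pi}\sum_{i<j}(k_i-2)(k_j-2)
\Big(\frac1{k_i}+\frac1{k_j}\Big)\log|z_i-z_j| .\label{eq:R}
\end{align}

\begin{theorem}[Kronecker limit formula]\label{th:kronecker}
For every $S\in\cQ_1$,
\begin{equation}\label{eq:bounded}
\sum_{\ell(C)\le L}\Mod(C)=b\log L+O_S(1)\qquad(L\to\infty),
\end{equation}
and
\begin{equation}\label{eq:kronecker}
\sum_C\frac{\Mod(C)}{\ell(C)^{s}}=\frac bs+R(S)+\gamma(\cM)+o(1)
\qquad(s\to0^+).
\end{equation}
The number $\gamma(\cM)$ depends only on the closure $\cM$ of the $\SL$-orbit
of $S$.
\end{theorem}

In particular, one constant $\gamma(\cQ_1)$ serves all surfaces with dense
orbit.

\begin{remark}
Suppose that $S$ is the quotient by $\pm1$ of a torus with parameter $\tau$.
The left side of~\eqref{eq:kronecker} is then $2^{-1-s/2}E(\tau,1+s/2)$, where
$E$ is the Eisenstein series of the modular group. Here $b=3/\pi$ and
\[
R(S)=-\frac3{2\pi}\log\big(\operatorname{Im}\tau\,|\eta(\tau)|^4\big)
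+\text{const},
\]
so we recover the classical formula. In general, the known expression for the
determinant of the Laplacian of a polyhedral sphere~\cite{Kokotov} gives
$R=-\frac3\pi\log\det\Delta+\text{const}$ on $\cQ_1$. We do not use this
interpretation.
\end{remark}

\subsection{Closed geodesics separating two points}

Theorem~\ref{th:kronecker} is a linear combination of simpler statements, one
for each pair $i\ne j$. Let
\begin{gather}
a_m=K\prod_{l\neq m}(z_m-z_l)^{k_l-2},\qquad
b_{ij}=\frac1\pi\Big(\frac1{k_i}+\frac1{k_j}\Big),\label{eq:bij}\\
R_{ij}(S)=\frac1\pi\log|z_i-z_j|
+\frac1{\pi k_i}\log\frac{2|a_i|^{1/2}}{k_i}
+\frac1{\pi k_j}\log\frac{2|a_j|^{1/2}}{k_j}.\label{eq:Rij}
\end{gather}
If $S$ is made of a sheet of unit conductivity, then the resistance between
the disks of small radius $r$ around $P_i$ and $P_j$ is
$b_{ij}\log(1/r)+R_{ij}(S)+o(1)$.

A closed geodesic on $S$ is a simple curve, so it cuts the sphere in two. Set
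$\chi_{ij}(C)=1$ if the core curve of $C$ separates $P_i$ from $P_j$, and
$\chi_{ij}(C)=0$ otherwise. Define
\[
M_{ij}(S,L)=\sum_{\ell(C)\le L}\chi_{ij}(C)\Mod(C).
\]

\begin{theorem}[Ohm's law]\label{th:ohm}
For every $S\in\cQ_1$ and all $i\ne j$, the function
\[
E_{ij}(L)=M_{ij}(S,L)-b_{ij}\log L-R_{ij}(S)
\]
is bounded for $L\ge1$. The limit
$\gamma_{ij}(\cM)=\lim_{T\to\infty}\frac1T\int_0^TE_{ij}(e^t)\,dt$
exists and depends only on the orbit closure $\cM$ of $S$. Moreover,
\begin{equation}\label{eq:ohm}
\sum_C\chi_{ij}(C)\frac{\Mod(C)}{\ell(C)^{s}}
=\frac{b_{ij}}s+R_{ij}(S)+\gamma_{ij}(\cM)+o(1)\qquad(s\to0^+).
\end{equation}
\end{theorem}

The modulus of a cylinder is its resistance. Thus the separating cylinders of
circumference at most $L$, although they cross one another, add up like
resistors in series between two electrodes of radius $1/L$.

\subsection*{Strategy of the proof}
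In genus zero $R_{ij}$ is locally the real part of a holomorphic function on
the stratum. Hence its mean over each circle in a Teichm\"uller disk is known
exactly. The Koebe theorem shows that $R_{ij}$ differs from the total modulus
of the short separating cylinders by a function whose means over these circles
are bounded. Finally, the mean of that total modulus over a circle of radius
$t$ is a smoothed count of the cylinders of $S$ of circumference up to about
$e^t$. The three steps combine into one exact identity,
Proposition~\ref{pr:identity}.

\subsection{Counting trajectories of right-angled billiards}

As in~\cite{AEZ}, a table $\Pi$ in the family $\cB(k_1,\dots,k_n)$ is a flat
disk with piecewise geodesic boundary and with angles $k_i\pi/2$ at the corners
$P_i$. It need not embed in the plane. Closed trajectories come in maximal
bands, and a band $B$ has a length $\ell(B)$ and a width $w(B)$. Trajectories
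are not oriented. In a sum marked with a prime, the finitely many bands
parallel to a side are counted with weight $1/2$.

\begin{theorem}\label{th:odd}
Let $\Pi$ be any right-angled table and let $P_i\neq P_j$ be two corners. Call
a band \emph{odd} if its trajectories make an odd number of reflections per
period on a boundary arc from $P_i$ to $P_j$. Then
\begin{equation}\label{eq:odd}
\sum_{B\ \mathrm{odd},\ \ell(B)\le L}\frac{w(B)}{\ell(B)}
=\frac1{2\pi}\Big(\frac1{k_i}+\frac1{k_j}\Big)\log L+O_\Pi(1).
\end{equation}
If $N(L)$ counts the odd bands of length at most $L$ with weight
$w(B)\ell(B)/\area(\Pi)$, then
\begin{equation}\label{eq:weak}
\frac1T\int_0^TN(e^t)e^{-2t}\,dt
=\frac1{4\pi}\Big(\frac1{k_i}+\frac1{k_j}\Big)\frac1{\area(\Pi)}
+O_\Pi\Big(\frac1T\Big).
\end{equation}
\end{theorem}

There is no exceptional set of tables, and the other corners play no role.

For example, let $\Pi$ be L-shaped, let $P_j$ be the reflex corner and let $P_i$
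be a right angle. The odd bands are those running along a generalized diagonal
from $P_i$ to one of the four other right angles. For every L-shaped table,
including the lattice ones, the constant in~\eqref{eq:weak} is
$1/(3\pi\area(\Pi))$.

The shape of the table enters in the next term. Write $\Pi$ as the image of the
upper half-plane under a Schwarz--Christoffel map $f$, with
$f'(z)=c\prod_i(z-z_i)^{k_i/2-1}$ and real $z_i$. The double of $\Pi$ is the flat
sphere $S_\Pi$ with $q=(f')^2dz^2$, so $R(S_\Pi)$ is given by~\eqref{eq:R} with
$K=c^2$.

\begin{theorem}\label{th:billiard}
For every right-angled table of area $1/2$, with $\cM$ the orbit closure of
$S_\Pi$,
\[
2\sideset{}{'}\sum_B\frac{w(B)}{\ell(B)^{1+s}}
=\frac bs+R(S_\Pi)+\gamma(\cM)+o(1)\qquad(s\to0^+).
\]
For almost every table of area $1/2$ in $\cB(k_1,\dots,k_n)$ one also has
\begin{equation}\label{eq:sharp}
2\sideset{}{'}\sum_{\ell(B)\le L}\frac{w(B)}{\ell(B)}
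=b\log L+R(S_\Pi)+\gamma(\cQ_1)+o(1)\qquad(L\to\infty).
\end{equation}
\end{theorem}

In the last statement of this introduction the constants $\gamma$ cancel. Four
boundary points $Q_1,\dots,Q_4$, in cyclic order, cut $\partial\Pi$ into four
arcs. Subdivide the bands along the trajectories through these points. Put
$\varepsilon(B)=1$ if the number of reflections is odd on the arcs $Q_1Q_2$ and
$Q_3Q_4$ and even on the other two. Put $\varepsilon(B)=-1$ if it is even on
$Q_1Q_2$ and $Q_3Q_4$ and odd on the other two, and $\varepsilon(B)=0$ in all
remaining cases.

\begin{theorem}\label{th:riemann}
For every right-angled table and almost every choice of $Q_1,\dots,Q_4$, the
points $x_m=f^{-1}(Q_m)$ satisfy
\[
\log\left|\frac{(x_1-x_2)(x_3-x_4)}{(x_1-x_4)(x_2-x_3)}\right|
=4\pi\lim_{s\to0^+}\sideset{}{'}\sum_B\varepsilon(B)\,
\frac{w(B)}{\ell(B)^{1+s}} .
\]
\end{theorem}

By continuity these cross-ratios determine the boundary values of the Riemann
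map up to a M\"obius transformation.

\subsection{Reader's guide}
In \S\ref{sec:mean} we compute the means of the resistance over circles, and
in \S\ref{sec:cylinders} we compare the resistance with the moduli of long
cylinders. Both sections are elementary. Theorems~\ref{th:kronecker}
and~\ref{th:ohm} are proved in \S\ref{sec:counting}, and the statements on
billiards in \S\ref{sec:billiards}.

The bounded remainders, including Theorem~\ref{th:odd}, use only two estimates
of Eskin and Masur. The theorem of Eskin, Mirzakhani and Mohammadi is needed
only for the constant terms.

\subsection{Historical remarks}
The number $b/2\pi$ is the Siegel--Veech constant $c_{\mathit{area}}$. Eskin,
Kontsevich and Zorich~\cite{EKZ} computed it and showed that in genus zero it
does not depend on the orbit closure. The resulting weak asymptotics for all
tables, which is~\eqref{eq:bounded} with remainder $o(\log L)$, is stated
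in~\cite{AEZ}.

The idea of comparing a function with known Laplacian on Teichm\"uller disks to
a sum of moduli of cylinders comes from~\cite{EKZ}, where the function is
$\log\det\Delta$. We use the resistance in its place. This isolates each pair
of points, and it gives the value of $c_{\mathit{area}}$ needed in~\cite{AEZ}
without the analytic Riemann--Roch theorem.

For lattice surfaces, Veech~\cite{Veech} counted cylinders by Eisenstein
series, and Goldstein~\cite{Goldstein} proved a limit formula for such series.
For Teichm\"uller curves, identities among counting constants can also be
obtained from relations between divisor classes, as
in~\cite{Bainbridge,CM}. Nevo, R\"uhr and Weiss~\cite{NRW} obtained a power
saving in the counting problem for almost every surface. Solan~\cite{Solan}
has announced equidistribution of expanding horospheres in the space of
translation surfaces; we do not use it.

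Our results have three limitations. They say nothing about irrational polygons,
and in particular nothing about the question on obtuse triangles recalled
in~\cite{AEZ}. For an arbitrary table the second term is obtained in the mean,
and with a sharp cutoff only for almost every table. The constants $\gamma$ are
expressed as integrals over $\cM$, see~\eqref{eq:gamma}, and are not evaluated.

\section{The resistance on a Teichm\"uller disk}\label{sec:mean}

Fix $i\ne j$. The function
\begin{equation}\label{eq:u}
u=\frac1{2\pi}\log\left|\frac{z-z_i}{z-z_j}\right|
\end{equation}
is the potential of a unit current between $P_i$ and $P_j$. A change of the
coordinate $z$ only adds a constant to it. Near $P_m$, the flat distance to
$P_m$ is
\[
r_m=\frac2{k_m}|a_m|^{1/2}|z-z_m|^{k_m/2}(1+o(1)).
\]
Consequently, near $P_i$ and near $P_j$ respectively,
\begin{equation}\label{eq:robin}
u=\frac{\log r_i}{\pi k_i}+c_i+o(1),\qquad
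u=-\frac{\log r_j}{\pi k_j}+c_j+o(1),
\end{equation}
and a substitution gives $c_j-c_i=R_{ij}(S)$. Hence $R_{ij}$ depends only on the
flat metric. Multiplying all lengths by $\lambda$ adds $b_{ij}\log\lambda$ to
it.

Let $g_t=\operatorname{diag}(e^t,e^{-t})$, let $r_\theta$ be the rotation by
$\theta$, and let $e_\phi=(\cos\phi,\sin\phi)$. For a function $\psi$ on $\cQ_1$
put
\[
A_t\psi(S)=\frac1{2\pi}\int_0^{2\pi}\psi(g_tr_\theta S)\,d\theta .
\]

\begin{lemma}\label{lm:mean}
For all $S\in\cQ_1$ and $t\ge0$,
\[
A_tR_{ij}(S)=R_{ij}(S)+b_{ij}\log\cosh t .
\]
\end{lemma}

\begin{proof}
For $|\mu|<1$, let $S_\mu$ be obtained by composing the flat charts of $S$ with
$w\mapsto w+\mu\bar w$. Its periods depend holomorphically on $\mu$.

After fixing three of the $z_m$, the remaining ones together with $K$ are local
coordinates on the stratum. The periods are also local coordinates, and they
are holomorphic functions of the former ones. Hence $K$ and the $z_m$ are
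locally holomorphic in $\mu$. By~\eqref{eq:Rij} the function
$\mu\mapsto R_{ij}(S_\mu)$ is harmonic in the unit disk, so its mean over the
circle $|\mu|=\tanh t$ is $R_{ij}(S)$.

For $\mu=e^{-2i\theta}\tanh t$, the map $w\mapsto(w+\mu\bar w)\cosh t$ is
$r_{-\theta}g_tr_\theta$. Therefore
$R_{ij}(g_tr_\theta S)=R_{ij}(S_\mu)+b_{ij}\log\cosh t$.
\end{proof}

\begin{lemma}\label{lm:moduli}
For all $S\in\cQ_1$, $\kappa>0$ and $t\geq0$,
\[
\frac1{2\pi}\int_0^{2\pi}M_{ij}(g_tr_\theta S,\kappa)\,d\theta
=\frac1{2\pi}\int_0^{2\pi}M_{ij}\big(S,\kappa|g_te_\phi|\big)\,d\phi .
\]
\end{lemma}

\begin{proof}
All terms are nonnegative, so we may treat one cylinder $C$ at a time. After
shifting $\theta$ we may assume that $C$ is horizontal. Its image under
$g_tr_\theta$ has the same area and separates the same points. Its
circumference is $\ell(C)|g_te_\theta|$, and so its modulus is
$\Mod(C)|g_te_\theta|^{-2}$.

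Let $\phi$ be the direction of $g_te_\theta$. Then
\[
d\phi=|g_te_\theta|^{-2}\,d\theta,\qquad
|g_te_\theta|^{-1}=|g_{-t}e_\phi|=|g_te_{\phi+\pi/2}| .
\]
Thus $C$ contributes to the left side $\chi_{ij}(C)\Mod(C)$ times the
proportion of angles $\phi$ with $\ell(C)\le\kappa|g_te_\phi|$. This is also its
contribution to the right side.
\end{proof}

\section{The resistance and long cylinders}\label{sec:cylinders}

In this section $S$ has area one, $\Sigma=\{P_1,\dots,P_n\}$, and
$\sigma=\sigma(S)$ is the length of the shortest saddle connection. Implied
constants depend only on $k_1,\dots,k_n$. Call a cylinder \emph{long} if
$h(C)>4$.

\begin{proposition}\label{pr:long}
We have
\[
R_{ij}(S)=\sum_{C\ \mathrm{long}}\chi_{ij}(C)\Mod(C)+O(1/\sigma).
\]
\end{proposition}

The sum can be as large as $\sigma^{-2}$. What matters below is that the
remainder has an exponent smaller than $2$.

\subsection{Elementary flat geometry}

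The boundary of a cylinder consists of saddle connections, so
$\ell(C)\ge\sigma$. Let $D_m(\rho)$ be the open ball of radius $\rho$ about
$P_m$. For $\rho\le\sigma/2$ these balls are disjoint embedded Euclidean cones,
because a first tangency at radius $\rho$ produces a saddle connection of length
$2\rho$. Comparing areas gives $\sigma<2$.

\begin{lemma}\label{lm:disk}
Let $p$ be at distance at least $\rho$ from $\Sigma$. Let $D\subset\R^2$ be the
open disk of radius $\rho$ about $0$, and let $\iota:D\to S$ be a local isometry
with $\iota(0)=p$. Suppose that $\iota(w)=\iota(w')$ and $v=w'-w\neq0$. Then $p$
lies in a cylinder of circumference at most $|v|$, at distance at least
$\sqrt{\rho^2-|v|^2/4}$ from both of its ends.
\end{lemma}

\begin{proof}
There is a map $T(x)=\pm x+\text{const}$ with $T(w)=w'$ and $\iota\circ T=\iota$
near $w$. This equality extends to the convex set $D\cap T^{-1}D$. If the sign
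were negative, this set would contain the fixed point $(w+w')/2$ of $T$, and
$\iota$ would not be injective near that point.

So $T$ is the translation by $v$. For $x$ orthogonal to $v$ with
$|x|^2<\rho^2-|v|^2/4$, the segment from $x-v/2$ to $x+v/2$ is then mapped onto a
closed geodesic.
\end{proof}

\begin{lemma}\label{lm:disjoint}
Cylinders of modulus greater than $1$ are pairwise disjoint. There are at most
$n-3$ of them.
\end{lemma}

\begin{proof}
If distinct cylinders $C$ and $C'$ meet, they are transverse. A closed geodesic
of each then crosses the other from end to end. Hence $\ell(C)\ge h(C')$ and
$\ell(C')\ge h(C)$, so that $\Mod(C)\Mod(C')\le1$.

The core curves of disjoint maximal cylinders are essential, non-peripheral and
pairwise non-isotopic in $S\setminus\Sigma$. There are at most $n-3$ such
curves.
\end{proof}

A long cylinder has $\ell(C)<1/4$, so Lemma~\ref{lm:disjoint} applies to it.

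\subsection{Oscillation of the potential}

\begin{lemma}\label{lm:koebe}
On a path of length $\lambda$ avoiding $D_i(\sigma/4)$ and $D_j(\sigma/4)$, the
oscillation of the function~\eqref{eq:u} is $O(1+\lambda/\sigma)$.
\end{lemma}

\begin{proof}
It suffices to bound the oscillation of $u$ on the ball of radius $\sigma/16$
about a point $p$ of the path. We place this ball in a larger disk $\Omega$.

If $p$ is at distance at least $\sigma/4$ from $\Sigma$, let $\Omega$ be the ball
of radius $\sigma/4$ about $p$. It is an embedded Euclidean disk by
Lemma~\ref{lm:disk}, since no cylinder has circumference less than $\sigma$.
Otherwise $p\in D_m(\sigma/4)$ for some $m\ne i,j$, and we let
$\Omega=D_m(\sigma/2)$.

In both cases $\Omega$ avoids $P_i$ and $P_j$. It is conformally the unit disk,
and our ball corresponds to a subset of $\{|w|\le\rho_0\}$, where $\rho_0<1$
depends only on the $k_m$. The function $\zeta=(z-z_i)/(z-z_j)$ is holomorphic,
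injective and nowhere zero on $\Omega$. By the Koebe quarter theorem,
\[
\left|\frac{\zeta'(w)}{\zeta(w)}\right|\le\frac4{1-|w|^2}.
\]
Hence $u=\frac1{2\pi}\log|\zeta|$ has bounded oscillation on $\{|w|\le\rho_0\}$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:long}}

Let $\delta$ be a shortest path from $P_i$ to $P_j$. It meets $D_i(\sigma/4)$ in
an initial segment, ending at a point $p$, and it meets $D_j(\sigma/4)$ in a
final segment, starting at a point $p'$.

The function $u-\frac1{\pi k_i}\log r_i$ is bounded and harmonic on the
punctured cone $D_i(\sigma/2)\setminus\{P_i\}$. So its mean over
$\partial D_i(\sigma/4)$ is the constant $c_i$ of~\eqref{eq:robin}. By
Lemma~\ref{lm:koebe} the oscillation of $u$ on this circle is bounded. Thus
$u(p)=c_i+O(1+|\log\sigma|)$. The same argument applies at $P_j$, and we get
\begin{equation}\label{eq:ends}
R_{ij}(S)=u(p')-u(p)+O(1/\sigma).
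\end{equation}

If $\delta$ enters a long cylinder $C$, it crosses it from end to end. It cannot
do so twice. Indeed, two successive intersections with the middle geodesic of
$C$ would be at distance more than $4$ along $\delta$ and less than $1/4$ in
$S$. Therefore $\delta$ crosses $C$ once if $\chi_{ij}(C)=1$, and misses $C$
otherwise.

Let $C^\circ$ be the part of a long cylinder $C$ at distance at least $1$ from
both ends. We estimate the increment of $u$ along $\delta$ inside and outside
these sets.

Suppose that $\chi_{ij}(C)=1$. The flux of $\nabla u$ through any closed geodesic
of $C$, towards $P_j$, equals $1$. So the mean of $u$ over such a geodesic is an
affine function of the height, with slope $1/\ell(C)$. By Lemma~\ref{lm:koebe},
the oscillation of $u$ on each boundary circle of $C^\circ$ is $O(1/\sigma)$. The
increment of $u$ along $\delta\cap C^\circ$ is therefore
\begin{equation}\label{eq:inside}
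\frac{h(C)-2}{\ell(C)}+O(1/\sigma)=\Mod(C)+O(1/\sigma).
\end{equation}

Next, every point at distance at least $3$ from $\Sigma$ lies in some $C^\circ$.
To see this, apply Lemma~\ref{lm:disk} with $\rho=3$. The map $\iota$ is not
injective on the unit disk, whose area exceeds that of $S$. So we may take
$|v|<2$, and the point lies in a cylinder at distance more than $2$ from both
ends.

Since $\delta$ is a shortest path, its part within distance $3$ of a given $P_m$
has length at most $6$. Hence the part of $\delta$ between $p$ and $p'$ lying
outside the sets $C^\circ$ has length at most $6n$. It has at most $n-2$
components by Lemma~\ref{lm:disjoint}. By Lemma~\ref{lm:koebe}, the total
increment of $u$ on these components is $O(1/\sigma)$. Together
with~\eqref{eq:ends} and~\eqref{eq:inside}, this proves the proposition. \qed

\section{Counting cylinders and ergodic theory on moduli space}
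\label{sec:counting}

We use the following two theorems. As in~\cite{AEZ}, they are applied to
quadratic differentials through the orientation double cover, with the
preimages of the $P_m$ marked.

\begin{NNTheorem}[Eskin--Masur {\cite[Theorems 5.1 and 5.2]{EM}}]
There are $\kappa>0$ and $c>0$, depending on the stratum, such that every
$S\in\cQ_1$ has at most $c\,\sigma(S)^{-3/2}$ saddle connections of length at
most $\kappa$. For every $S\in\cQ_1$ and $1\le\beta<2$,
\begin{equation}\label{eq:EM}
\sup_{t\ge0}A_t(\sigma^{-\beta})(S)<\infty .
\end{equation}
\end{NNTheorem}

\begin{NNTheorem}[Eskin--Mirzakhani--Mohammadi
{\cite[Theorems 2.1, 2.6, Proposition 2.16]{EMM}}]
Every orbit closure $\cM$ is an affine invariant submanifold, and there are
countably many of these. If $S$ has orbit closure $\cM$, and $\nu_\cM$ is the
affine probability measure on $\cM$, then for all $\varphi\in C_c(\cQ_1)$
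\begin{equation}\label{eq:EMM}
\lim_{T\to\infty}\frac1T\int_0^TA_t\varphi(S)\,dt=\int\varphi\,d\nu_\cM .
\end{equation}
\end{NNTheorem}

\subsection{An identity for the remainder}

With $\kappa$ as above, define a function on $\cQ_1$ by
\[
\psi_{ij}(S)=M_{ij}(S,\kappa)-b_{ij}\log\kappa-R_{ij}(S).
\]

\begin{proposition}\label{pr:identity}
We have $\psi_{ij}=O(\sigma^{-3/2})$. For every $S\in\cQ_1$ and $t\ge0$, the
function $E_{ij}$ of Theorem~\ref{th:ohm} satisfies
\begin{equation}\label{eq:identity}
\frac1{2\pi}\int_0^{2\pi}E_{ij}\big(\kappa|g_te_\phi|\big)\,d\phi
=A_t\psi_{ij}(S).
\end{equation}
\end{proposition}

\begin{proof}
Compare $M_{ij}(S,\kappa)$ with the sum in Proposition~\ref{pr:long}. Three kinds
of cylinders occur in only one of the two sums.
\begin{itemize}
\item Long cylinders with $\ell>\kappa$. There are at most $n-3$ of them, each of
modulus at most $\kappa^{-2}$.
\item Cylinders with $\ell\le\kappa$, $h\le4$ and modulus greater than $1$. There
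are at most $n-3$ of them, each of modulus at most $4/\sigma$.
\item Cylinders with $\ell\le\kappa$ and modulus at most $1$. There are
$O(\sigma^{-3/2})$ of them, because a saddle connection bounds at most two
cylinders.
\end{itemize}
This proves the first assertion. For the second, note that
\[
\frac1{2\pi}\int_0^{2\pi}\log|g_te_\phi|\,d\phi
=\frac1{2\pi}\int_0^{2\pi}\log\big|\cosh t+e^{-2i\phi}\sinh t\big|\,d\phi
=\log\cosh t .
\]
Now subtract the identity of Lemma~\ref{lm:mean} from that of
Lemma~\ref{lm:moduli}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:ohm}}

Fix $S$ and write
\[
m(x)=M_{ij}(S,\kappa e^x),\qquad H(x)=E_{ij}(\kappa e^x),\qquad
X_t(\phi)=\log|g_te_\phi| .
\]
Brackets $\langle\cdot\rangle$ denote the mean over $\phi$. Implied constants may
now depend on $S$. The function $m$ is nonnegative and nondecreasing. The
function $t\mapsto X_t(\phi)$ is convex and vanishes at $0$, and
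\begin{equation}\label{eq:X}
t+\log|\cos\phi|\le X_t(\phi)\le t\qquad(t\ge0).
\end{equation}

\subsubsection*{The remainder is bounded}
By Proposition~\ref{pr:identity} and~\eqref{eq:EM},
\begin{equation}\label{eq:smoothed}
\langle m(X_t)\rangle=b_{ij}t+O(1)\qquad(t\ge0).
\end{equation}
If $X_{t+2}<X_t$, then $X_t\le0$ by convexity. So for all $\phi$ we have
$m(X_{t+2})-m(X_t)\ge-m(0)$. When $|\cos\phi|\ge1/2$, which holds on two thirds
of the circle, \eqref{eq:X} gives $m(X_{t+2})-m(X_t)\ge m(t+1)-m(t)$. Hence
\[
\tfrac23\big(m(t+1)-m(t)\big)
\le\langle m(X_{t+2})\rangle-\langle m(X_t)\rangle+m(0)=O(1).
\]
For $t<0$ the increment $m(t+1)-m(t)$ is at most $m(1)$. Using~\eqref{eq:X}
again, we obtain
\[
0\le m(t)-m(X_t)=O\big(1-\log|\cos\phi|\big).
\]
The right side is integrable in $\phi$, so~\eqref{eq:smoothed} gives
$m(t)=b_{ij}t+O(1)$. This is the first assertion of the theorem.

Since $H(x)=O(1+|x|)$ for $x<0$, it also follows from~\eqref{eq:X} that
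\begin{equation}\label{eq:dominated}
H(X_t)=O\big(1-\log|\cos\phi|\big)\qquad(t\ge0).
\end{equation}

\subsubsection*{The mean of the remainder}
The function $\psi_{ij}$ is continuous at every surface having no cylinder of
circumference exactly $\kappa$. Indeed, a cylinder persists under small
deformations, with continuously varying height and circumference. The number of
new cylinders of circumference at most $\kappa$ is locally bounded, and their
heights tend to zero with the deformation.

The exceptional surfaces meet each $g_t$-orbit in a countable set, so they have
$\nu_\cM$-measure zero. Moreover $|\psi_{ij}|^{7/6}=O(\sigma^{-7/4})$.
By~\eqref{eq:EM}, the function $\psi_{ij}$ is uniformly integrable with respect
to the circle measures. Therefore~\eqref{eq:EMM} holds for $\varphi=\psi_{ij}$,
and by~\eqref{eq:identity}
\begin{equation}\label{eq:gamma}
\lim_{T\to\infty}\frac1T\int_0^T\langle H(X_t)\rangle\,dt
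=\int\psi_{ij}\,d\nu_\cM=:\gamma_{ij}(\cM).
\end{equation}

If $\cos\phi\ne0$, then $X_t-t$ is bounded and $dX_t/dt\to1$ as $t\to\infty$. As
$H$ is bounded on $[0,\infty)$, a change of variables shows that
\[
\frac1T\int_0^TH(X_t)\,dt-\frac1T\int_0^TH(t)\,dt\longrightarrow0 .
\]
By~\eqref{eq:dominated} we may average this over $\phi$. Thus $H(t)$ has mean
value $\gamma_{ij}(\cM)$, and so does its translate $E_{ij}(e^t)$.

\subsubsection*{The zeta function}
For $s>0$, summation by parts gives
\begin{align*}
\sum_C\chi_{ij}(C)\frac{\Mod(C)}{\ell(C)^s}
&=s\int_{-\infty}^\infty M_{ij}(S,e^t)e^{-st}\,dt\\
&=\frac{b_{ij}}s+R_{ij}(S)+s\int_0^\infty E_{ij}(e^t)e^{-st}\,dt+O(s)
\end{align*}
as $s\to0^+$. Ces\`aro convergence implies Abel convergence,
and~\eqref{eq:ohm} follows. \qed

\subsection{Proof of Theorem~\ref{th:kronecker}}

Put $v_i=2-k_i$. By the Gauss--Bonnet formula, the numbers $v_i$ add up to $2$ on
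each side of a closed geodesic. So for every cylinder
\begin{equation}\label{eq:GB}
\frac14\sum_{i<j}v_iv_j\,\chi_{ij}(C)=1 .
\end{equation}
We sum the formulas of Theorem~\ref{th:ohm} with coefficients $v_iv_j/4$. Since
$\sum_{j\ne i}v_j=2+k_i$, the leading coefficient is
\[
\frac14\sum_{i<j}v_iv_jb_{ij}=\frac1{4\pi}\sum_i\frac{(2-k_i)(2+k_i)}{k_i}=b .
\]
Up to a constant depending only on the $k_i$,
\[
\frac14\sum_{i<j}v_iv_jR_{ij}
=\frac1{4\pi}\sum_{i<j}v_iv_j\log|z_i-z_j|
+\frac1{8\pi}\sum_iv_i\Big(1+\frac2{k_i}\Big)\log|a_i| .
\]
Substitute $\log|a_i|=\log|K|-\sum_{j\ne i}v_j\log|z_i-z_j|$. The coefficient of
$\log|K|$ becomes $b/2$. That of $\log|z_i-z_j|$ becomes
\[
\frac{v_iv_j}{4\pi}-\frac{v_iv_j}{8\pi}\Big(2+\frac2{k_i}+\frac2{k_j}\Big)
=-\frac{v_iv_j}{4\pi}\Big(\frac1{k_i}+\frac1{k_j}\Big).
\]
This is~\eqref{eq:R}. We let $\gamma(\cM)$ be
$\frac14\sum_{i<j}v_iv_j\gamma_{ij}(\cM)$ plus the omitted constant. \qed

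\section{Billiards in right-angled polygons}\label{sec:billiards}

A billiard trajectory in $\Pi$ lifts to a geodesic on $S_\Pi$ which changes
sheet at each reflection. A closed trajectory not parallel to a side makes an
even number of reflections per period. Its band lifts to two cylinders, mirror
images of each other, with circumference $\ell(B)$ and height $w(B)$. A band
parallel to a side lifts to one such cylinder. Thus a sum over cylinders is
twice the corresponding primed sum over bands.

\begin{proof}[Proof of Theorem~\ref{th:odd}]
Rescaling the table changes only the bounded terms, so we may assume that
$S_\Pi$ has area one. The boundary arc is a path from $P_i$ to $P_j$ on $S_\Pi$,
and reflections on it are crossings of this path. Hence the odd bands
correspond to the cylinders with $\chi_{ij}=1$, and~\eqref{eq:odd} follows from
Theorem~\ref{th:ohm}.

By~\eqref{eq:odd}, the sum of $w/\ell$ over the odd bands in any dyadic range of
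lengths is bounded. So $N(L)=O(L^2)$. Integrating term by term, we get
\[
\int_0^TN(e^t)e^{-2t}\,dt
=\frac1{2\area(\Pi)}\sum_{B\ \mathrm{odd},\ \ell(B)\le e^T}\frac{w(B)}{\ell(B)}
-\frac{N(e^T)}{2e^{2T}}+O(1),
\]
which gives~\eqref{eq:weak}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:billiard}]
The first formula is~\eqref{eq:kronecker} for $S_\Pi$.

For the second we use two results of~\cite{AEZ}, both valid for almost every
table. The area-weighted number of bands of length at most $L$ is asymptotic to
a constant times $L^2$. And by Chaika's theorem in Appendix~C of~\cite{AEZ},
the circles $\{g_tr_\theta S_\Pi\}_\theta$ equidistribute with respect to the
Masur--Veech measure as $t\to\infty$.

Let $\psi$ and $H$ be the sums of the functions $\psi_{ij}$ and
$x\mapsto E_{ij}(\kappa e^x)$ with coefficients $v_iv_j/4$. By~\eqref{eq:GB} and
summation by parts, the first result shows that $H(t+y)-H(t)$ tends to a linear
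function of $y$ as $t\to\infty$, locally uniformly in $y$. This linear function
is zero, because $H$ is bounded on $[0,\infty)$. Now~\eqref{eq:identity},
\eqref{eq:X} and~\eqref{eq:dominated} give
\[
H(t)-A_t\psi(S_\Pi)=\big\langle H(t)-H(X_t)\big\rangle\longrightarrow0 .
\]
By the second result and uniform integrability,
$A_t\psi(S_\Pi)\to\int\psi\,d\nu_{\cQ_1}$. In view of~\eqref{eq:gamma} and the
definition of $\gamma(\cQ_1)$, this is~\eqref{eq:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:riemann}]
Both sides are invariant under rescaling, so assume that $S_\Pi$ has area one.
Mark the four points on $S_\Pi$, give them the indices $1,\dots,4$, and let $\cM$
be the orbit closure of the marked surface.

Add the formulas~\eqref{eq:ohm} for the pairs $12$ and $34$, and subtract those
for $14$ and $23$. The poles cancel, and so do the terms of~\eqref{eq:Rij}
containing the $a_m$. Since
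$\chi_{12}+\chi_{34}-\chi_{14}-\chi_{23}=2\varepsilon$, we obtain
\[
4\lim_{s\to0^+}\sideset{}{'}\sum_B\varepsilon(B)\frac{w(B)}{\ell(B)^{1+s}}
=\frac1\pi\log\left|\frac{(x_1-x_2)(x_3-x_4)}{(x_1-x_4)(x_2-x_3)}\right|
+(\gamma_{12}+\gamma_{34}-\gamma_{14}-\gamma_{23})(\cM).
\]
It remains to show that, for almost every quadruple, $\cM$ is invariant under
renaming the four points. The measure $\nu_\cM$ is then invariant as well, and
the four constants are equal by~\eqref{eq:gamma}.

There are countably many orbit closures. After discarding a null set, we may
therefore assume that $\cM$ contains a set of boundary quadruples of positive
measure. In period coordinates the boundary quadruples form, locally, a real
affine space of dimension four. The complex span of its directions is the space
$V$ of all motions of the four marked points.

The cone over $\cM$ is locally a finite union of complex linear subspaces. One of
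them meets such an affine space in positive measure, so it contains $V$. The
spaces $V$ form a flat subbundle, and $\cM$ is the image of a connected manifold
whose tangent bundle is also flat. Hence $V$ is tangent to every branch of
$\cM$.

It follows that $\cM$ meets each fiber of the map forgetting the four points in
an open and closed set. These fibers are connected, so $\cM$ is a union of
fibers. In particular it is invariant under renaming the points.
\end{proof}

\end{document}
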